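\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem*{note}{Note}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Eigenstate entanglement from Hall-Littlewood cubature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bethe roots of the periodic $q$-boson chain are the nodes of a cubature rule for Hall-Littlewood polynomials. By comparing this rule with Bernstein-Szeg\H{o} quadratures in one variable, we determine the volume-law term of the entanglement entropy for every Bethe eigenstate of bounded density, and for blocks covering any fraction of the ring. This term does not depend on the coupling $0\leq q<1$: it is that of the free-fermion state with the same quantum numbers. The same formula is proved for the repulsive Lieb-Liniger gas with bounded rapidities. It follows that typical eigenstates of the chain obey the free-fermion Page curve, which lies strictly below that of random states. This establishes, for the $q$-boson chain, the behavior proposed for interacting integrable systems by LeBlond, Mallayya, Vidmar and Rigol.
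\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
A random pure state of a large quantum system is almost maximally entangled \cite{page}, and the eigenstates of chaotic Hamiltonians are expected to behave alike. Free fermions do not. Their average eigenstate entanglement entropy is proportional to the volume, but its coefficient stays below Page's value as soon as the block covers a positive fraction of the system \cite{vhbr}. From exact diagonalization of the XXZ chain, LeBlond, Mallayya, Vidmar and Rigol \cite{lmvr} proposed that this deficit persists in \emph{interacting} integrable models, and that the coefficient is very close to, or equal to, the free one; see \cite{review} for a survey and \cite{xyz} for further numerical evidence. The analytic results known to us concern free models \cite{afc,vhbr} or states with a bounded number of excitations \cite{mbsa,cdds}. As far as we know, neither the deficit nor the value of the coefficient has been proved for a Bethe Ansatz model with nontrivial scattering.

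The aim of this paper is to prove both for the $q$-boson chain. In fact we compute the volume-law term of each individual eigenstate, and we do the same for the Lieb-Liniger gas. Our starting point is the observation of van Diejen and Emsiz \cite{cubature} that Bethe roots are cubature nodes, so that sums over a finite lattice can be traded for integrals against the Hall-Littlewood weight. The logarithm of this weight differs from that of the circular unitary ensemble by a positive quadratic form. Replacing the form by a tangent plane yields a product of Bernstein-Szeg\H{o} weights. The Bethe roots are then also nodes of a quadrature rule in a \emph{single} variable, whose discrete orthogonality relations produce free-fermion states. It turns out that subexponentially many tangent planes capture the whole eigenstate.

The paper is arranged as follows.

Section \ref{sec2} introduces the eigenstates and the cubature rule that normalizes them, and states the main result (Theorem \ref{main:thm}).

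In Section \ref{sec3} the eigenstates are expressed through Slater determinants and contractions that act on the two blocks separately.

The entropy is extracted from this representation in Section \ref{sec4}.

Section \ref{sec5} carries the argument over to the Lieb-Liniger gas.

In Section \ref{sec6} we average over the spectrum and compare with Page's value.

\begin{note}
We write $\eta(\nu):=-\nu\log\nu-(1-\nu)\log(1-\nu)$. If a vector $\phi$ in a tensor product of two Hilbert spaces has Schmidt coefficients $s_i\geq0$, then $\|\phi\|_{(p)}:=(\sum_i s_i^p)^{1/p}$. For $p\geq1$ this is a (Schatten) norm, which does not increase under a tensor product of contractions. The entanglement entropy of a unit vector is $S(\phi):=-\sum_i s_i^2\log s_i^2$. By Jensen's inequality,
\begin{equation}\label{jensen}
(1-\alpha)S(\phi)\leq\log\|\phi\|_{(2\alpha)}^{2\alpha}\qquad(\alpha>0).
\end{equation}
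Subsets of $\{1,\dots,N\}$ are identified with their indicator vectors. Implied constants depend only on the coupling and on the density bound $\rho$ introduced below.
\end{note}

\section{Bethe eigenstates associated with Hall-Littlewood polynomials}\label{sec2}
Throughout, $0\leq q<1$. The ring has $L$ sites and carries $N\geq1$ particles, and $M:=L+N$.

\subsection{Hall-Littlewood polynomials}
Let $\mathcal H_{L,N}$ be the Hilbert space with orthonormal basis $|\mu\rangle$ labeled by
\[
\Lambda_{L,N}:=\{\mu\in\mathbb Z^N\mid L>\mu_1\geq\dots\geq\mu_N\geq0\}.
\]
The vector $\mu$ lists the positions of the particles, and $\mathrm m_x(\mu)$ denotes the number of them at site $x$. The $q$-boson Hamiltonian is
\[
H=-\sum_{x\bmod L}(\beta_{x+1}^*\beta_x+\beta_x^*\beta_{x+1}),
\]
where $\beta_x$ removes a particle from $x$ with amplitude $[\mathrm m_x]^{1/2}$, and $[n]:=(1-q^n)/(1-q)$. The Hall-Littlewood polynomial
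\[
P_\mu(z):=\sum_{\sigma\in S_N}z_{\sigma_1}^{\mu_1}\cdots z_{\sigma_N}^{\mu_N}\prod_{i<j}\frac{z_{\sigma_i}-qz_{\sigma_j}}{z_{\sigma_i}-z_{\sigma_j}}
\]
is symmetric and has degree at most $\mu_1$ in each variable. Put $\delta_\mu:=\prod_x1/[\mathrm m_x(\mu)]!$. By \cite[\S10]{mac}, the polynomials $\delta_\mu^{1/2}P_\mu$ are orthonormal with respect to
\begin{equation}\label{weight}
\frac1{N!}\Delta(z)\,\mathrm dz,\qquad\Delta(z):=\prod_{i\neq j}\frac{1-z_i/z_j}{1-qz_i/z_j},
\end{equation}
where $\mathrm dz$ is the normalized Haar measure on the torus $\mathbb T^N$. The Bethe vector is
\[
\Psi_L(z):=\sum_{\mu\in\Lambda_{L,N}}\delta_\mu^{1/2}P_\mu(z)\,|\mu\rangle .
\]

Cutting the ring into blocks of $\ell$ and $L-\ell$ sites identifies $\mathcal H_{L,N}$ with $\bigoplus_n\mathcal H_{\ell,n}\otimes\mathcal H_{L-\ell,N-n}$. Grouping the permutations according to the set $I$ of variables assigned to the first block gives the familiar splitting (cf. \cite{ik})
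\begin{subequations}
\begin{gather}
\Psi_L(z)=\sum_{I\subset\{1,\dots,N\}}\Psi_I,\label{split:a}\\
\Psi_I:=\prod_{j\in I^c}\Bigl(z_j^\ell\prod_{i\in I}\frac{z_j-qz_i}{z_j-z_i}\Bigr)\,\Psi_\ell(z_I)\otimes\Psi_{L-\ell}(z_{I^c}).\label{split:b}
\end{gather}
\end{subequations}

\subsection{Positions of the nodes}
Let
\[
u(k):=\frac{1-q^2}{1-2q\cos k+q^2}=\sum_{m\in\mathbb Z}q^{|m|}e^{imk},\qquad v(k):=\int_0^ku(k')\,\mathrm dk',
\]
so that $e^{iv(k)}=(e^{ik}-q)/(1-qe^{ik})$. To $\xi\in\mathbb R^N$ we attach $z_j:=e^{i\xi_j}$ and the counting function
\begin{equation}\label{Z}
Z(k):=Lk+\sum_{j=1}^Nv(k-\xi_j).
\end{equation}
It is increasing, and $Z(k+2\pi)=Z(k)+2\pi M$. As in \cite{diag,cubature}, the map $\xi\mapsto(Z(\xi_1),\dots,Z(\xi_N))$ is the gradient of a convex Morse function, with Hessian
\[
\mathsf H_{jl}=Z'(\xi_j)\delta_{jl}-u(\xi_j-\xi_l),\qquad\mathsf H\geq L\,\mathrm{Id}.
\]
This map is therefore a diffeomorphism of $\mathbb R^N$, and the Bethe equations
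\begin{equation}\label{BAE}
Z(\xi_j)=2\pi J_j\qquad(j=1,\dots,N)
\end{equation}
have a unique solution for every vector of quantum numbers in
\[
\mathcal J:=\bigl\{J\in(\mathbb Z+\tfrac{N+1}2)^N\mid J_1>\dots>J_N>J_1-M\bigr\}.
\]
The solution satisfies $\xi_1>\dots>\xi_N>\xi_1-2\pi$. We call the set $\{z_1,\dots,z_N\}$ a \emph{node}. At a node, $\Psi_L(z)$ is an eigenvector of $H$ and of the higher commuting integrals \cite{bik,diag,korff}.

The ordered lift $\xi$ of a node is unique up to powers of the move $\xi\mapsto(\xi_N+2\pi,\xi_1,\dots,\xi_{N-1})$, which raises $|J|:=\sum_jJ_j$ by $L$. So the nodes are labeled by the $J\in\mathcal J$ with $0\leq|J|<L$.

Suppose that $F(J)$ depends only on the set $\{J_j\bmod M\}$, up to rotation. Then $t\mapsto\sum_{|J|=t}F(J)$ has the periods $N$ and $M$, and hence the period $\gcd(N,M)$, which divides $L$. The $J$ with $0\leq|J|<M$ label the $N$-element sets of residues modulo $M$. Consequently
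\begin{equation}\label{count}
\sum_{\text{nodes}}F=\frac LM\sum_{N\text{-element sets}}F .
\end{equation}
In particular, there are $\frac LM\binom MN=|\Lambda_{L,N}|$ nodes.

\subsection{Cubature rule}
The next proposition is a variant for $\mathbb T^N$ of the cubature rule in \cite{cubature}, with Christoffel weights of Gaudin-Korepin type \cite{gaudin,korepin,norm}. We do not claim it as new, but include a short proof to fix the normalization. (For related summations over Bethe roots, cf. \cite{tw}.)

\begin{proposition}[Cubature and Norms]\label{cub:prp}
If $F$ is a symmetric Laurent polynomial whose exponents are all less than $L$ in absolute value, then
\begin{equation}\label{cubature}
\frac1{N!}\int_{\mathbb T^N}F\Delta\,\mathrm dz=\sum_{\text{\rm nodes}}\frac{F(z)\Delta(z)}{\det\mathsf H}.
\end{equation}
The Bethe vectors at the nodes form an orthogonal basis of $\mathcal H_{L,N}$, and
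\begin{equation}\label{norm}
\|\Psi_L(z)\|^2=\det\mathsf H/\Delta(z).
\end{equation}
\end{proposition}

\begin{proof}
The map $\varpi(z):=(e^{iZ(\xi_j)})_j$ is a covering of $\mathbb T^N$ with Jacobian $\det\mathsf H$. The image of the measure $F\Delta\,\mathrm dz$ under $\varpi$ has the smooth density $w\mapsto\sum_{\varpi(z)=w}F\Delta/\det\mathsf H$. Its Fourier coefficients are
\[
\int_{\mathbb T^N}F\Delta\prod_jz_j^{Lb_j}\prod_{i<j}\Bigl(\frac{z_i-qz_j}{z_j-qz_i}\Bigr)^{b_i-b_j}\mathrm dz\qquad(b\in\mathbb Z^N).
\]
Suppose that $\max_jb_j>0$, and multiply by $t$ all the $z_i$ for which $b_i$ is maximal. For $|t|=1$ the integral does not change. If $z_i$ is rescaled and $z_j$ is not, the pole of $\Delta$ at $z_i=qz_j$ is cancelled, because $b_i>b_j$. The integrand is thus holomorphic in $|t|\leq1$, and it vanishes at $t=0$ by the bound on the exponents of $F$. So the coefficient is zero. The remaining $b\neq0$ follow by complex conjugation.

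The density is therefore constant. Evaluating it at $w=(-1)^{N-1}(1,\dots,1)$ gives \eqref{cubature}, since $\Delta$ vanishes where two coordinates coincide.

Taking $F=P_\mu\overline{P_\nu}$ shows that the matrix $[(\delta_\mu\Delta(z)/\det\mathsf H)^{1/2}P_\mu(z)]$, with rows labeled by $\mu$ and columns by nodes, has orthonormal rows. It is square, so its columns are orthonormal too. This last step is the duality used in \cite{cubature}.
\end{proof}

From now on we assume that $N\leq\rho L$ for a fixed $\rho\geq1$. Then
\begin{equation}\label{Zbounds}
L\leq Z'=O(L),\qquad Z''=O(L).
\end{equation}
The matrix $[u(\xi_j-\xi_l)]$ is positive semidefinite. After its rows are divided by $Z'(\xi_j)$, its trace is $O(1)$ and its row sums are at most $1-L/\max Z'$. Its eigenvalues are then nonnegative, bounded away from $1$, and of bounded sum, whence
\begin{equation}\label{kappa}
\kappa:=\Bigl(\prod_jZ'(\xi_j)\Big/\det\mathsf H\Bigr)^{1/2}=O(1).
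\end{equation}

\subsection{Statement of the result}
For $J\in\mathcal J$ let $\psi_J$ be the normalized Bethe vector, and let $S(\psi_J)$ be its entanglement entropy for a block of $\ell$ consecutive sites. Put $f:=\ell/L$ and
\begin{equation}\label{sine}
\mathsf K:=\left[\frac{\sin\pi f(J_j-J_l)}{\pi(J_j-J_l)}\right]_{1\leq j,l\leq N},
\end{equation}
with $f$ on the diagonal. This matrix is a compression of an orthogonal projection on $\ell^2(\mathbb Z)$, so $0\leq\mathsf K\leq1$.

For comparison, consider free fermions on a ring of $M$ sites that occupy the plane waves $e^{2\pi iJ_jx/M}$. Let $S_{\rm free}(J)$ be the entanglement entropy of this state for a block of $\lfloor fM\rfloor$ sites.

\begin{theorem}[Eigenstate Entanglement]\label{main:thm}
Let $0\leq q<1$ and $\rho\geq1$. Uniformly in $1\leq\ell<L$, $N\leq\rho L$ and $J\in\mathcal J$,
\[
S(\psi_J)=\Tr\eta(\mathsf K)+O(L^{7/8}\log L)=S_{\rm free}(J)+O(L^{7/8}\log L).
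\]
\end{theorem}

\begin{remark}
No randomness or regularity of the quantum numbers is assumed. The roots $\xi_j$ do depend on $q$, in general by amounts of order one. The coupling drops out only when the entropy is expressed through $J$.
\end{remark}

\section{Reduction to Slater determinants via Bernstein-Szeg\H{o} quadrature}\label{sec3}
We fix a node $z$. For real vectors $d,d'\in\mathbb R^N$ let
\[
\mathcal B(d,d'):=-\sum_{i,j}d_id'_j\log(1-qz_i/z_j),\qquad\mathcal E(d):=\mathcal B(d,d).
\]
The form $\mathcal B$ is Hermitian, and because $q\geq0$,
\begin{equation}\label{positive}
\mathcal E(d)=\sum_{m\geq1}\frac{q^m}m\Bigl|\sum_jd_jz_j^m\Bigr|^2\geq0.
\end{equation}
The same notation is used for arbitrary finite families of points on $\mathbb T$. With $V(w):=\prod_{i<j}(w_i-w_j)$, the weight \eqref{weight} in $n$ variables reads
\begin{equation}\label{DeltaE}
\Delta(w)=(1-q)^n|V(w)|^2e^{\mathcal E(w)}.
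\end{equation}

\subsection{Comparison of Christoffel-Darboux kernels}
To a \emph{reference set} $R\subset\{1,\dots,N\}$ of size $n$ we attach
\[
D_R(w):=\prod_{r\in R}(1-qw/z_r),\qquad\Theta_R(w):=w^\ell\prod_{r\in R}\frac{w-qz_r}{z_r-qw}.
\]
Thus $\Theta_R(e^{ik})=e^{iZ_R(k)}$, where $Z_R(k):=\ell k+\sum_{r\in R}v(k-\xi_r)$.

The functions $p/D_R$, with $p$ a polynomial of degree less than $\ell+n$, form the subspace $H^2\ominus\Theta_RH^2$ of $L^2(\mathbb T)$. Let $a_R(w)\in\mathbb C^{\ell+n}$ be the vector of values at $w$ of an orthonormal basis of this space. The reproducing kernel is (cf. \cite{szego,clark})
\begin{equation}\label{kernel}
\langle a_R(w),a_R(w')\rangle=\frac{1-\Theta_R(w)\overline{\Theta_R(w')}}{1-w\overline{w'}},\qquad\|a_R(e^{ik})\|^2=Z_R'(k).
\end{equation}
The objects of the second block, obtained by replacing $(\ell,R)$ by $(L-\ell,R^c)$, are marked with a tilde.

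\begin{lemma}[Domination]\label{dom:lem}
There is a contraction $C_R:\bigwedge^n\mathbb C^{\ell+n}\to\mathcal H_{\ell,n}$ such that, for all $w\in\mathbb T^n$ with distinct components,
\[
\Psi_\ell(w)=\frac{e^{\mathcal E(R)/2}\prod_iD_R(w_i)}{(1-q)^{n/2}\,V(w)}\;C_R\bigl(a_R(w_1)\wedge\dots\wedge a_R(w_n)\bigr).
\]
\end{lemma}

\begin{proof}
Since $\mathcal E(w-R)\geq0$, we have $\mathcal E(w)\geq2\operatorname{Re}\mathcal B(w,R)-\mathcal E(R)$. By \eqref{DeltaE} this means that
\[
\Delta(w)\geq(1-q)^ne^{-\mathcal E(R)}|V(w)|^2\prod_i|D_R(w_i)|^{-2}.
\]
Let $F$ be a symmetric polynomial of degree less than $\ell$ in each variable. The function
\[
(1-q)^{n/2}e^{-\mathcal E(R)/2}F(w)V(w)\Big/\prod_iD_R(w_i)
\]
is antisymmetric and lies in $H^2\ominus\Theta_RH^2$ in each variable. By the inequality, its norm in $L^2(\mathrm dw/n!)$ is at most the norm of $F$ in $L^2(\Delta\,\mathrm dw/n!)$.

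So this linear map is a contraction. Write it as a matrix, using the orthonormal basis $\delta_\mu^{1/2}P_\mu$ in the source and the orthonormal basis of Slater determinants in the target. The transposed matrix is $C_R$.
\end{proof}

We extend $C_R$ by zero to the other exterior powers.

\subsection{Finite-dimensional orthogonality relations}
Let $\epsilon_j:=e^{-i(Z_R(\xi_j)-\xi_j)/2}$ and
\[
\mathbf a_j:=\frac{\epsilon_j\,a_R(z_j)}{\sqrt{Z'(\xi_j)}},\qquad\mathbf b_j:=\frac{\epsilon_j\,\Theta_R(z_j)\,\tilde a_R(z_j)}{\sqrt{Z'(\xi_j)}}.
\]

\begin{lemma}[Quadrature]\label{quad:lem}
For every $R$, the vectors $\mathbf a_j\oplus\mathbf b_j$ are orthonormal. The Gram matrix $\mathsf G$ of the $\mathbf a_j$ has the entries
\begin{equation}\label{G}
\mathsf G_{jl}=\frac{\sin\frac12\bigl(Z_R(\xi_j)-Z_R(\xi_l)\bigr)}{\sqrt{Z'(\xi_j)Z'(\xi_l)}\,\sin\frac12(\xi_j-\xi_l)},\qquad\gamma_j:=\mathsf G_{jj}=\frac{Z_R'(\xi_j)}{Z'(\xi_j)}.
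\end{equation}
\end{lemma}

\begin{proof}
Eq. \eqref{G} restates \eqref{kernel}. Adding the kernels of $a_R$ and $\Theta_R\tilde a_R$ gives the kernel \eqref{kernel} for $\Theta_R\tilde\Theta_R=e^{iZ}$. By the Bethe equations \eqref{BAE}, this function takes the same value at all the $z_j$. So the sum of the kernels at $(z_j,z_l)$ equals $Z'(\xi_j)\delta_{jl}$.
\end{proof}

For $T\in\mathbb C^N$ consider the Slater determinant
\[
\Phi_R(T):=\bigwedge_{j=1}^N(T_j\mathbf a_j\oplus\mathbf b_j)=\sum_I\Bigl(\prod_{i\in I}T_i\Bigr)\Phi_{R,I},
\]
viewed in the tensor product of the two exterior algebras. Here
\[
\Phi_{R,I}:=\varepsilon(I)\bigwedge_{i\in I}\mathbf a_i\otimes\bigwedge_{j\in I^c}\mathbf b_j,
\]
and $\varepsilon(I)$ is the sign of the shuffle $(I,I^c)$.

\begin{proposition}[Slater Expansion]\label{slater:prp}
For every $R$ there is a number $\omega_R$ of modulus one such that, for all $I$ with $|I|=|R|$,
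\[
\Psi_I/\|\Psi_L(z)\|=\kappa\,\omega_R\,e^{\mathcal E(I-R)}\,(C_R\otimes\tilde C_R)\Phi_{R,I}.
\]
\end{proposition}

\begin{proof}
Let $n=|R|$, and apply Lemma \ref{dom:lem} to both factors in \eqref{split:b}. The denominators combine to
\[
V(z_I)V(z_{I^c})\prod_{i\in I,\,j\in I^c}(z_j-z_i)=(-1)^{n(N-n)}\varepsilon(I)V(z).
\]
The other scalar factors are
\[
(1-q)^{-N/2}e^{(\mathcal E(R)+\mathcal E(R^c))/2}\,e^{-\mathcal B(I,R)-\mathcal B(I^c,R^c)-\mathcal B(I,I^c)}\prod_{j\in I^c}z_j^{\ell+n}.
\]
Because $I-R=R^c-I^c$, bilinearity gives
\begin{multline*}
\mathcal B(I,R)+\mathcal B(I^c,R^c)+\mathcal B(I,I^c)\\
=\mathcal E(R)+\mathcal E(R^c)+\mathcal B(R^c,R)-\mathcal E(I-R)-\mathcal B(I^c,R)+\mathcal B(R,I^c).
\end{multline*}
Up to a phase that depends only on $R$,
\[
e^{\mathcal B(I^c,R)-\mathcal B(R,I^c)}\prod_{j\in I^c}z_j^{\ell+n}=\prod_{j\in I^c}\Theta_R(z_j).
\]
Furthermore, $\mathcal E(R)+\mathcal E(R^c)+2\operatorname{Re}\mathcal B(R^c,R)=\mathcal E(z)$. By \eqref{DeltaE}, the factors that do not depend on $I$ thus have modulus $\Delta(z)^{-1/2}$. Hence
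\[
\Psi_I=\omega_R\Bigl(\prod_jZ'(\xi_j)\Big/\Delta(z)\Bigr)^{1/2}e^{\mathcal E(I-R)}(C_R\otimes\tilde C_R)\Phi_{R,I}.
\]
It remains to divide by the square root of \eqref{norm}.
\end{proof}

\subsection{Schmidt coefficients}
We recall a standard fact about free fermions (cf. \cite{peschel}). The vectors $T_j\mathbf a_j$ and $\mathbf b_j$ have the Gram matrices $\mathsf A:=[T_j\mathsf G_{jl}\overline{T_l}]$ and $1-\mathsf G$. Put $\mathsf W:=(\mathsf A+1-\mathsf G)^{1/2}$. By Hadamard's inequality,
\begin{equation}\label{hadamard}
\|\Phi_R(T)\|^2=\det\mathsf W^2\leq\prod_j\bigl(|T_j|^2\gamma_j+1-\gamma_j\bigr).
\end{equation}
If $\Phi_R(T)\neq0$, let $\nu_1,\dots,\nu_N\in[0,1]$ be the eigenvalues of $\mathsf X:=\mathsf W^{-1}\mathsf A\mathsf W^{-1}$. Diagonalizing both Gram matrices simultaneously shows that the squared Schmidt coefficients are $\det\mathsf W^2\prod_{i\in I}\nu_i\prod_{i\notin I}(1-\nu_i)$. Therefore
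\begin{equation}\label{schatten}
\|\Phi_R(T)\|_{(2\alpha)}^{2\alpha}=(\det\mathsf W^2)^\alpha\prod_i\bigl(\nu_i^\alpha+(1-\nu_i)^\alpha\bigr).
\end{equation}

\section{Proof of Theorem \ref{main:thm}}\label{sec4}
We may assume that $L$ is large, since all the entropies involved are at most $N\log2$. For a function $\varphi$ and $d\in\mathbb R^N$ we write $\varphi(d):=\sum_jd_j\varphi(\xi_j)$.

\subsection{Test functions}
Choose $m_0=O(\log L)$ such that $\sum_{m>m_0}q^m\leq L^{-10}$. Let $\varphi_0:=1$, and let $\varphi_1,\dots,\varphi_{2m_0}$ be the functions $\cos mk$ and $\sin mk$ with $1\leq m\leq m_0$. We use only the following properties, which are clear from \eqref{positive} and the Fourier series of $u$.
\begin{itemize}
\item[(a)] The $\varphi_s$ are real, $|\varphi_s|\leq1$, and $\varphi_s'=O(\log L)$.
\item[(b)] If $\sum_jd_j=0$, then
\[
\mathcal E(d)=\sum_{s\geq1}c_s\varphi_s(d)^2+\sum_{i,j}\Gamma_{ij}d_id_j,
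\]
where $0\leq c_s\leq1$, and $\Gamma$ is real and positive semidefinite with $\Gamma_{jj}\leq L^{-10}$.
\item[(c)] If all $|d_j|\leq1$, then $\sum_jd_ju(k-\xi_j)=O(1+\max_{s\geq0}|\varphi_s(d)|)$, uniformly in $k$.
\end{itemize}

\subsection{Balanced reference sets}
Let $\gamma=(\gamma_1,\dots,\gamma_N)$ be as in \eqref{G}. We call $R$ \emph{balanced} if
\[
|\varphi_s(R-\gamma)|\leq L^{3/4}\qquad(0\leq s\leq2m_0).
\]

\begin{lemma}[Uniform Splitting]\label{bal:lem}
If $R$ is balanced, then $Z_R'/Z'=f+O(L^{-1/4})$.
\end{lemma}

\begin{proof}
Put $e:=Z_R'/Z'-f$, so that $\gamma_j=f+e(\xi_j)$. Since $\ell=fL$,
\[
e(k)Z'(k)=\sum_j(R_j-\gamma_j)\,u(k-\xi_j)+\sum_je(\xi_j)\,u(k-\xi_j).
\]
The first sum is $O(L^{3/4})$ by (c). The second is at most $(Z'(k)-L)\max|e|$ in absolute value. At a point where $|e|$ is maximal, this gives $L\max|e|=O(L^{3/4})$.
\end{proof}

\begin{lemma}[Comparison with the Sine Matrix]\label{sine:lem}
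Let $R$ be balanced, and let $T_j=\exp(i\tau(\xi_j)+g_j)$, where $\tau$ is a real function with $|\tau'|\leq L^{1/2}$ and the $g_j$ are real with $|g_j|\leq1/L$. Then for $|\alpha-1|\leq\frac14$,
\[
\log\|\Phi_R(T)\|_{(2\alpha)}^{2\alpha}\leq(1-\alpha)\Tr\eta(\mathsf K)+O\bigl(|1-\alpha|L^{7/8}\log L+(1-\alpha)^2L+1\bigr).
\]
\end{lemma}

\begin{proof}
We first show that, in the Hilbert-Schmidt norm,
\begin{equation}\label{HS}
\|\mathsf A-\mathsf K\|_{\rm HS}^2=O(L^{3/4}).
\end{equation}
Write $D:=J_j-J_l$. If $|D|\leq L^{1/4}$, then $\xi_j-\xi_l=O(L^{-3/4})$. By \eqref{BAE}, \eqref{Zbounds} and Lemma \ref{bal:lem},
\begin{align*}
Z_R(\xi_j)-Z_R(\xi_l)&=2\pi D\bigl(f+O(L^{-1/4})\bigr),\\
\sqrt{Z'(\xi_j)Z'(\xi_l)}\,\sin\tfrac12(\xi_j-\xi_l)&=\pi D\bigl(1+O(L^{-3/4})\bigr).
\end{align*}
Also $T_j\overline{T_l}=1+O(L^{-1/4})$. So these $O(L^{5/4})$ entries of $\mathsf A-\mathsf K$, including the diagonal ones, are $O(L^{-1/4})$.

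By \eqref{BAE} and \eqref{Zbounds}, all off-diagonal entries of $\mathsf A$ and $\mathsf K$ are $O(1/\min(|D|,M-|D|))$. Those for which this minimum exceeds $L^{1/4}$ contribute $O(NL^{-1/4})$ to \eqref{HS}. The remaining ones have $M-|D|\leq L^{1/4}$, and there are $O(L^{1/2})$ of them. This proves \eqref{HS}.

The case $T_j=1$ gives the same bound for $\mathsf G-\mathsf K$, so $\|\mathsf W^2-1\|_{\rm HS}=O(L^{3/8})$. We may assume that $\Phi_R(T)\neq0$. Now
\[
\mathsf X-\mathsf A=(1-\mathsf W)\mathsf X+\mathsf W\mathsf X(1-\mathsf W),
\]
with $\|\mathsf X\|\leq1$, $\|\mathsf W\|\leq2$ and $\|1-\mathsf W\|_{\rm HS}\leq\|1-\mathsf W^2\|_{\rm HS}$. Hence $\|\mathsf X-\mathsf K\|_{\rm HS}=O(L^{3/8})$.

By the Hoffman-Wielandt and Cauchy-Schwarz inequalities, the ordered eigenvalues $\nu_i$ of $\mathsf X$ and $\nu_i^0$ of $\mathsf K$ satisfy $\sum_i|\nu_i-\nu_i^0|=O(L^{7/8})$. The function $\eta$ is concave, and $|\eta(\nu)-\eta(\nu')|\leq\eta(|\nu-\nu'|)$. It follows that
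\begin{equation}\label{trace}
\Tr\eta(\mathsf X)=\Tr\eta(\mathsf K)+O(L^{7/8}\log L).
\end{equation}
Finally, uniformly in $\nu\in[0,1]$,
\[
\log\bigl(\nu^\alpha+(1-\nu)^\alpha\bigr)=(1-\alpha)\eta(\nu)+O((1-\alpha)^2),
\]
and $\det\mathsf W^2=O(1)$ by \eqref{hadamard}. The lemma now follows from \eqref{schatten}.
\end{proof}

The restrictions of the free plane waves to the block have, up to phases, the Gram matrix \eqref{G} with $Z(k)=Mk$, $Z_R(k)=\lfloor fM\rfloor k$ and $\xi_j=2\pi J_j/M$. The proofs of \eqref{HS} and \eqref{trace} apply to it, so
\begin{equation}\label{free}
S_{\rm free}(J)=\Tr\eta(\mathsf K)+O(L^{7/8}\log L).
\end{equation}

\subsection{Decomposition into cells}
Proposition \ref{slater:prp} is useful only when $\mathcal E(I-R)$ is small. We therefore split the sum \eqref{split:a} into cells, each with its own reference set.

Fix a function $h\geq0$ of Gevrey class $2$, supported in $[-1,1]$, with $\sum_{y'\in\mathbb Z}h(y-y')=1$. For $\lambda=(n,\lambda_1,\dots,\lambda_{2m_0})\in\mathbb Z^{2m_0+1}$ put
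\[
\chi_\lambda(I):=\mathbf 1_{|I|=n}\prod_{s=1}^{2m_0}h(\varphi_s(I)-\lambda_s),\qquad\psi_\lambda:=\sum_I\chi_\lambda(I)\,\frac{\Psi_I}{\|\Psi_L(z)\|}.
\]
Then $\psi_J=\sum_\lambda\psi_\lambda$. Only $e^{O(\log^2L)}$ of the functions $\chi_\lambda$ are nonzero. For each of them we choose a set $R$ with $\chi_\lambda(R)\neq0$.

We also choose a tilt $t\varphi$. If $R$ is balanced, we take $t=0$. Otherwise we pick $\varphi\in\{\varphi_0,\dots,\varphi_{2m_0}\}$ with $|\varphi(R-\gamma)|>L^{3/4}$, and we take $t=\pm L^{-1/4}/\rho$ with the sign of $\varphi(R-\gamma)$. For $s\geq1$ let $t_s:=t$ if $\varphi=\varphi_s$, and $t_s:=0$ otherwise. The functions
\[
h_s(y):=h(y-\lambda_s)\exp\bigl(c_s(y-\varphi_s(R))^2-t_s(y-\varphi_s(R))\bigr)
\]
satisfy uniform Gevrey bounds, because $|\varphi_s(R)-\lambda_s|\leq1$. Hence
\begin{equation}\label{gevrey}
h_s(y)=\int_{\mathbb R}\hat h_s(\tau_s)e^{i\tau_sy}\,\mathrm d\tau_s,\qquad|\hat h_s(\tau_s)|=O\bigl(e^{-c_0|\tau_s|^{1/2}}\bigr),
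\end{equation}
with an absolute constant $c_0>0$.

Let $g\in\mathbb R^N$ be a centered Gaussian vector with covariance $2\Gamma$, and put $g(I):=\sum_{i\in I}g_i$. By (b), for $|I|=n$,
\[
\chi_\lambda(I)e^{\mathcal E(I-R)}=e^{t\varphi(I-R)}\;\mathbb E\,e^{g(I)-g(R)}\prod_{s\geq1}h_s(\varphi_s(I)).
\]
(For $\varphi=\varphi_0$ this uses $\varphi_0(I-R)=0$.) We insert \eqref{gevrey} and apply Proposition \ref{slater:prp}. Since $C_R\otimes\tilde C_R$ annihilates the terms with $|I|\neq n$, the result is
\begin{subequations}
\begin{gather}
\psi_\lambda=\kappa\,\omega_R\,(C_R\otimes\tilde C_R)\;\mathbb E\int e^{-g(R)-t\varphi(R)}\,\Phi_R(T)\prod_{s\geq1}\hat h_s(\tau_s)\,\mathrm d\tau_s,\label{rep:a}\\
T_j:=\exp\bigl(i\tau(\xi_j)+g_j+t\varphi(\xi_j)\bigr),\qquad\tau:=\sum_{s\geq1}\tau_s\varphi_s.\label{rep:b}
\end{gather}
\end{subequations}

\subsection{Conclusion of the proof}
Let $g^*:=\max_j|g_j|$. We combine \eqref{hadamard} with Hoeffding's inequality $\gamma_je^{x}+1-\gamma_j\leq e^{\gamma_jx+x^2/8}$ to get
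\begin{equation}\label{integrand}
e^{-g(R)-t\varphi(R)}\|\Phi_R(T)\|\leq\exp\bigl(2Ng^*-t\varphi(R-\gamma)+Nt^2/4\bigr).
\end{equation}
The $g_j$ have variance at most $2L^{-10}$, so
\[
\mathbb E\,e^{2Ng^*}=O(L),\qquad\mathbb E\bigl[e^{2Ng^*}\mathbf 1_{g^*>1/L}\bigr]=O(e^{-L}).
\]
By \eqref{kappa} and \eqref{gevrey}, the number of cells, the factor $\kappa$ and the total variation of $\prod_s\hat h_s\,\mathrm d\tau_s$ are all $e^{O(\log^2L)}$.

We discard three contributions to $\psi_J=\sum_\lambda\psi_\lambda$.
\begin{itemize}
\item[(i)] The cells whose reference set is not balanced. For these the right-hand side of \eqref{integrand} is at most $\exp(2Ng^*-3L^{1/2}/(4\rho))$.
\item[(ii)] In the other cells, the part of \eqref{rep:a} where $g^*>1/L$.
\item[(iii)] In the other cells, the part of \eqref{rep:a} where some $|\tau_s|>L^{1/4}$. Its total variation is at most $\exp(O(\log^2L)-c_0L^{1/8}/2)$.
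\end{itemize}
For large $L$ their sum has norm less than $1/L$. Let $\psi'$ be what remains, and let $\phi:=\psi'/\|\psi'\|$.

Both $\psi_J$ and $\phi$ are linear combinations of the product vectors $\Psi_I$. Their reduced density matrices are therefore supported in a common space of dimension at most $2^N$. By the Fannes-Audenaert inequality \cite{aud},
\[
S(\psi_J)=S(\phi)+O(1).
\]

Every Slater determinant that occurs in $\psi'$ satisfies the hypotheses of Lemma \ref{sine:lem}, because $t=0$, $g^*\leq1/L$, and $\tau'=O(L^{1/4}\log^2L)$ by (a). We use the triangle inequality for $\|\cdot\|_{(2\alpha)}$ and the fact that $C_R$ and $\tilde C_R$ are contractions. Together with \eqref{jensen}, this gives for $|\alpha-1|\leq\frac14$:
\[
(1-\alpha)\bigl(S(\phi)-\Tr\eta(\mathsf K)\bigr)\leq O\bigl(|1-\alpha|L^{7/8}\log L+(1-\alpha)^2L+\log^2L\bigr).
\]
The choice $\alpha=1-L^{-1/2}$ bounds $S(\phi)$ from above, and the choice $\alpha=1+L^{-1/2}$ bounds it from below. Thus $S(\psi_J)=\Tr\eta(\mathsf K)+O(L^{7/8}\log L)$. In view of \eqref{free}, this proves Theorem \ref{main:thm}.\qed

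\section{Bethe eigenstates of the Lieb-Liniger gas}\label{sec5}
Consider now $N$ bosons on a circle of length $L\geq2$, with the Hamiltonian $-\sum_j\partial_{x_j}^2+2c\sum_{i<j}\delta(x_i-x_j)$, where $c>0$ \cite{ll}.

\subsection{Wave functions and orthogonality}
The Bethe vector $\Psi_L(k)$ is the function
\[
x\mapsto\sum_{\sigma\in S_N}e^{i(k_{\sigma_1}x_1+\dots+k_{\sigma_N}x_N)}\prod_{i<j}\frac{k_{\sigma_i}-k_{\sigma_j}-ic}{k_{\sigma_i}-k_{\sigma_j}}
\]
on the domain $L>x_1>\dots>x_N>0$. Define $Z$ and $\mathsf H$ as before, with $v(k):=2\arctan(k/c)$ and $u:=v'$. For $J_1>\dots>J_N$ in $\mathbb Z+\frac{N+1}2$, Eq. \eqref{BAE} has a unique real solution $\xi$, and the resulting vectors form an orthogonal eigenbasis \cite{yy,dorlas}. Put
\[
\Delta(k):=\prod_{i<j}\frac{(k_i-k_j)^2}{(k_i-k_j)^2+c^2}.
\]
We rely on two published facts.
\begin{itemize}
\item Korepin's formula \cite{korepin}: $\|\Psi_L(\xi)\|^2=\det\mathsf H/\Delta(\xi)$.
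\item The Plancherel formula \cite{gaudin,ho}: if $\phi$ is square integrable on $\ell>x_1>\dots>x_n>0$ and $F(k):=\int\phi\,\Psi_\ell(k)\,\mathrm dx$, then
\[
\|\phi\|^2=\frac1{n!\,(2\pi)^n}\int_{\mathbb R^n}|F|^2\Delta\,\mathrm dk .
\]
\end{itemize}

\subsection{Entanglement entropy}
Let $\psi_J$ be the normalized eigenstate, and let $S(\psi_J)$ be its entanglement entropy for an arc of length $\ell=fL$.

\begin{theorem}[Eigenstate Entanglement in the Continuum]\label{ll:thm}
Let $c>0$ and $\rho\geq1$. Uniformly in $0<\ell<L$ and in all quantum numbers with $\max_j|J_j|\leq\rho L$,
\[
S(\psi_J)=\Tr\eta(\mathsf K)+O(L^{7/8}\log L),
\]
with $\mathsf K$ taken from Eq. \eqref{sine}.
\end{theorem}

\begin{proof}
The hypothesis gives $N=O(L)$, and after enlarging $\rho$ we may assume that $N\leq\rho L$. Since $|Z(k)-Lk|\leq\pi N$, the roots lie in a fixed compact interval. The bounds \eqref{Zbounds} and \eqref{kappa} hold as before, because $u$ is a positive function with a positive Fourier transform. The splitting \eqref{split:b} holds with the scalar factor
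\[
\prod_{j\in I^c}\Bigl(e^{i\ell\xi_j}\prod_{i\in I}\frac{\xi_j-\xi_i-ic}{\xi_j-\xi_i}\Bigr).
\]

In Section \ref{sec3} we replace $1-qz_i/z_j$ by $c-i(\xi_i-\xi_j)$ in the definitions of $\mathcal B$ and $D_R$. We also replace $1-q$ by $c$, and we let $V$ be the Vandermonde determinant of the rapidities. Then \eqref{DeltaE} remains valid. With $w(k):=k/(k+ic)$, which lies in the open unit disc,
\begin{equation}\label{cayley}
c-i(k-k')=\frac{c\,\bigl(1-w(k)\overline{w(k')}\bigr)}{\bigl(1-w(k)\bigr)\bigl(1-\overline{w(k')}\bigr)}.
\end{equation}
So for $\sum_jd_j=0$,
\[
\mathcal E(d)=\sum_{m\geq1}\frac1m\Bigl|\sum_jd_jw(\xi_j)^m\Bigr|^2\geq0 .
\]
The same holds for arbitrary real points, and positivity was used only for vectors of sum zero.

The function $\Theta_R:=e^{iZ_R}=e^{i\ell k}\overline{D_R}/D_R$ extends to an inner function in the upper half-plane. The subspace $H^2\ominus\Theta_RH^2$ of $L^2(\mathrm dk/2\pi)$ has the reproducing kernel
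\[
i\,\frac{1-\Theta_R(k)\overline{\Theta_R(k')}}{k-k'}.
\]
It contains $p\,\hat\phi/D_R$ whenever $p$ is a polynomial with $\deg p<n$ and $\hat\phi(k)=\int_0^\ell\phi(x)e^{ikx}\,\mathrm dx$ with $\phi\in L^2$. Indeed, this function lies in $H^2$, and its quotient by $\Theta_R$ lies in $\overline{H^2}$. In each variable, $FV/\prod_iD_R(k_i)$ is a finite sum of such functions. Lemma \ref{dom:lem} thus follows from the Plancherel formula, with $a_R$ taking values in $\ell^2$.

Lemma \ref{quad:lem} holds with $\epsilon_j=e^{-iZ_R(\xi_j)/2}$, and with $\frac12(\xi_j-\xi_l)$ in place of its sine. The proof of Proposition \ref{slater:prp} is the same, with $e^{i\ell\xi_j}$ in place of $z_j^{\ell+n}$ and with Korepin's formula in place of \eqref{norm}.

In Section \ref{sec4} we restrict $k$ to the compact interval that contains the roots. There $|w|$ is bounded away from $1$. As test functions we take $1$ and the real and imaginary parts of $w^m$ for $1\leq m\leq m_0=O(\log L)$. Properties (a) and (b) are clear. Property (c) follows by inserting \eqref{cayley} into $u(k-k')=2\operatorname{Re}\,(c-i(k-k'))^{-1}$ and expanding the geometric series. In the proof of \eqref{HS}, the off-diagonal entries are now $O(1/|D|)$. The rest of Section \ref{sec4} is unchanged.
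\end{proof}

\section{Specialization to typical eigenstates: the Page curve}\label{sec6}
We return to the $q$-boson chain, and let $L\to\infty$ with $N/M\to\vartheta\in(0,1)$ and $\ell/L\to f\in(0,1)$. Then $M^{-1}\log\dim\mathcal H_{L,N}\to\eta(\vartheta)$. The entanglement entropy of a random vector in $\mathcal H_{L,N}$ is asymptotic to Page's value $f_*\eta(\vartheta)M$, where $f_*:=\min(f,1-f)$ (cf. \cite{review}).

Let $\mathsf P_f$ be the projection on $\ell^2(\mathbb Z)$ with kernel $\sin\pi f(x-y)/\pi(x-y)$. Let $\chi$ be the operator of multiplication by independent Bernoulli variables $\chi_x$ of mean $\vartheta$. Define
\[
\sigma(f,\vartheta):=\mathbb E\bigl[\eta(\chi\mathsf P_f\chi)_{00}\bigr].
\]

\begin{corollary}[Page Curve]\label{page:cor}
Let $\psi$ be drawn uniformly from the Bethe eigenbasis. For every $0\leq q<1$, the ratio $S(\psi)/M$ converges in probability and in mean to $\sigma(f,\vartheta)$, which is also the limit for free fermions at filling $\vartheta$. Moreover,
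\begin{equation}\label{bounds}
(4\log2)\,f(1-f)\,\vartheta(1-\vartheta)\leq\sigma(f,\vartheta)\leq f_*\eta(\vartheta)-2f_*^2\,\vartheta(1-\vartheta).
\end{equation}
In particular, the volume-law coefficient is positive, independent of $q$, and strictly smaller than Page's value.
\end{corollary}

\begin{proof}
The entropy $S_{\rm free}(J)$ depends only on $\{J_j\bmod M\}$ up to rotation. By Theorem \ref{main:thm} and \eqref{count}, it suffices to consider $\Tr\eta(\mathsf K)/M$ for a uniformly random set of $N$ among $M$ consecutive quantum numbers.

Approximate $\eta$ uniformly by a polynomial that vanishes at $0$. Approximate $\mathsf P_f$ by a banded Toeplitz contraction (a Fej\'er mean), so that the rows are close in $\ell^2$. Both steps change the normalized trace, as well as $\sigma$, by arbitrarily little. The trace is then a sum over the sites of a fixed function of finitely many neighboring occupation numbers. Any bounded number of these are asymptotically independent Bernoulli variables. The first two moments of the normalized trace therefore give the asserted convergence.

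For \eqref{bounds} we follow the moment argument of \cite{vhbr}. Since $\sigma(f,\vartheta)=\sigma(1-f,\vartheta)$, we may take $f=f_*$. Let $\mathsf C$ be the compression to the block of the projection onto the occupied plane waves. It has size $\lfloor fM\rfloor$, and $S_{\rm free}=\Tr\eta(\mathsf C)$. Furthermore,
\[
M^{-1}\Tr\mathsf C\to\vartheta f,\qquad M^{-1}\,\mathbb E\Tr\mathsf C^2\to\vartheta f^2+\vartheta^2f(1-f).
\]
The bounds now follow from
\[
(4\log2)\,\nu(1-\nu)\leq\eta(\nu)\leq\eta(\vartheta)+\eta'(\vartheta)(\nu-\vartheta)-2(\nu-\vartheta)^2.\qedhere
\]
\end{proof}

\begin{remark}
At unit density $N=L$ one has $\vartheta=\frac12$. The free-fermion numerics of \cite{vhbr} then indicate that the half-chain entropy of a typical $q$-boson eigenstate is about $0.54$ times Page's value.
\end{remark}

\begin{remark}
At $q=0$ the form $\mathcal E$ vanishes and $\Theta_R$ is a monomial of degree $\ell+|R|$. Proposition \ref{slater:prp} then reduces to the familiar identification of the phase model with free fermions on $M$ sites \cite{bik}. For $q>0$ the state is no longer a Slater determinant, and we make no claim about R\'enyi entropies of fixed index, to which the discarded cells may contribute.
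\end{remark}

\begin{remark}
The proof uses that the roots are real and that $\mathcal E$ is positive. It does not cover $q<0$, nor models with bound states. In particular, the question remains open for the XXZ chain, on which the numerical study \cite{lmvr} was carried out.
\end{remark}

\end{document}
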